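\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lemma}[Prop]{Lemma}
\newtheorem{Thm}{Theorem}
\newtheorem{Def}[Prop]{Definition}
\newtheorem{Rem}[Prop]{Remark}

\newcommand{\wt}{\operatorname{wt}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\numberwithin{equation}{section}

\title[Wieland gyration for fully packed webs]{Wieland gyration for fully packed webs and the Razumov--Stroganov correspondence in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Razumov--Stroganov correspondence expresses the ground state of the $O(1)$ loop model as a sum over fully packed loop configurations. Di Francesco and Zinn-Justin found an $\mathfrak{sl}_k$ analogue of this ground state and asked for a combinatorial interpretation of the integers $A_n^{(k)}$ in its sum rule. We introduce fully packed webs and extend Wieland gyration to them. We prove that, for every $k$, the ground state is the sum of all fully packed webs with explicit positive weights. We also show that these weights add up to $A_n^{(k)}$, which generalizes the alternating sign matrix theorem.
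\end{abstract}

\maketitle

\section*{Introduction}

Fully packed loop configurations (FPLs) on a square are in bijection with alternating sign matrices (ASMs). Razumov and Stroganov~\cite{RS} conjectured in 2001 that the numbers of FPLs with given link patterns are the components of the ground state of the $O(1)$ loop model. Cantini and Sportiello proved this~\cite{CS1} and later refined it~\cite{CS2}, in both cases by means of the gyration of Wieland~\cite{Wieland}.

The loop model is the case $k=2$ of a family of models attached to $U_q(\mathfrak{sl}_k)$. In 2005 Di Francesco and Zinn-Justin~\cite{DZ} studied their ground states on $kn$ sites at a particular root of unity. They showed that a weighted sum of the components equals
\[
A_n^{(k)}=\frac{\prod_{i=1}^{k-1}\prod_{j=0}^{n-1}((k+1)j+i)!}{\prod_{j=0}^{(k-1)n-1}(n+j)!}.
\]
These are the ASM numbers for $k=2$, and $1,5,90,5577,\dots$ for $k=3$. They asked for a combinatorial interpretation of these integers, possibly as domain wall partition functions, and pointed out that the components themselves are no longer integers. Similar sum rules were obtained for open boundaries~\cite{DF2}. To our knowledge, however, no counterpart of FPLs, and hence no Razumov--Stroganov correspondence, has been found for any $k\geq3$. \medskip

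In this article we establish such a correspondence for all $k$ and $n$. The role of link patterns is played by $\mathfrak{sl}_k$ webs, and that of FPLs by \emph{fully packed webs}, which are $k$-regular multigraphs on a $(k-1)n\times n$ grid. A vertical edge of multiplicity $j$ is weighted by the quantum integer $[j+1]$. Theorem~\ref{Thm:RS} states that the weighted sum of all fully packed webs is the ground state, and Theorem~\ref{Thm:Sum} that the total weight is $A_n^{(k)}$. For $k=2$ all weights are $1$, and we recover the theorem of Cantini and Sportiello and the ASM theorem.

The method comes from the work of Beil, Fischer and Nadeau~\cite{BFN} on FPLs in a triangle. There, gyration transports a perturbation from one side of the domain to the opposite side, and comparing the two ends gives linear relations between enumerations. We use gyration to detach a line from a fully packed web, and we perturb this line by a parameter. The line drifts through the web by local moves, turns around at the boundary and drifts back. The linear relation produced by this round trip implies the eigenvector equation.

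Several other ingredients are borrowed. Our gyration rests on the square relation for webs~\cite{MOY,CKM}; square moves on $\mathfrak{sl}_4$ webs were related to ASMs in~\cite{GPPSS}, and an $\mathfrak{sl}_4$ structure of the two-colour FPL model is described in~\cite{JZ}. The local moves of the line are a form of the Yang--Baxter equation. The passage from a one-parameter equation to the Hamiltonian follows~\cite{DF1,CS2}. \medskip

Section~\ref{Sec:Def} recalls webs and introduces fully packed webs. In Section~\ref{Sec:Gyr} we extend gyration to them, which leads to Theorem~\ref{Thm:Gyr}, and we state Theorems~\ref{Thm:RS} and~\ref{Thm:Sum}. The former is proven in Section~\ref{Sec:Drift}. Section~\ref{Sec:App} makes the case $k=3$ explicit and contains the proof of the latter.

%%%%%%%%%%%%%%%%
\section{Definitions and basic properties}
\label{Sec:Def}
%%%%%%%%%%%%%%%%

Fix integers $k,n\geq2$ and put $N=kn$, $m=(k-1)n$ and $\theta=\pi/(k+1)$. We write
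\[
q^x=e^{\mathrm{i}\theta x},\qquad [x]=\frac{\sin\theta x}{\sin\theta},\qquad [j]!=[1][2]\cdots[j].
\]
We will often use the identities
\begin{equation}\label{Eq:Trig}
[u][x+1]+[1-u][x]=[x+u],\qquad [1+u]-[1-u]=[2][u].
\end{equation}
By the choice of $\theta$, the numbers $[1],\dots,[k]$ are positive, and
\begin{equation}\label{Eq:Root}
[k+1-x]=[x],\qquad [j]!\,[k-j]!=[k]!\quad(0\leq j\leq k).
\end{equation}

\subsection{Webs}
We use the calculus of~\cite{MOY,CKM}, in the formulation by curves from~\cite{Robert}.

A \emph{web} is a directed plane graph in a disc with edge labels in $\{0,\dots,k\}$. Reversing an edge while replacing its label $j$ by $k-j$ does not change the web. After suitable reversals, each inner vertex must be a sink or a source whose labels add up to $k$. The edges that end on the boundary are the \emph{legs}. They are numbered counterclockwise from a base point.

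A \emph{state} assigns to each edge of label $j$ a $j$-subset of $\{1,\dots,k\}$, which is complemented under reversal, such that the sets at any sink or source are disjoint. For $a<b$, the edges that carry exactly one of $a$ and $b$ form disjoint curves, and we direct these curves so that they carry $a$. Draw the web in the upper half-plane, with vertical legs and the base point at infinity. The weight of a state is $q^{\vartheta/2\pi}$, where $\vartheta$ is the total clockwise turning angle of the curves of all pairs $a<b$. The \emph{invariant} $\langle W\rangle$ of a web $W$ is the tensor that records the total weight of the states for each choice of sets on the legs.

Invariants are unchanged by isotopy, and a linear relation between them remains valid inside any larger web. Edges labelled $0$ or $k$ and bivalent vertices may be erased. Two adjacent sinks, or two adjacent sources, may be contracted to one vertex. Replacing an edge of label $j$ from a source to a sink by $j$ parallel edges of label $1$ multiplies the invariant by $[j]!$.

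A web is \emph{thin} if all its labels are $1$ and all its inner vertices are $k$-valent sinks or sources. For a thin web $W$ with $|W|$ inner vertices we set
\[
\widehat W=([k]!)^{-|W|/2}\,\langle W\rangle .
\]

\subsection{The Hamiltonian}
Let $\cW_N$ be the span of the invariants of webs with $N$ incoming legs of label $1$. By the rules above it is spanned by thin webs. Let $\rho$ be the rotation, which moves the base point so that the number of each leg increases by one modulo $N$. It is a linear map on $\cW_N$ with $\rho^N=1$.

For $1\leq j\leq k$, let $P_j$ be $1/[j]!$ times the web that merges $j$ parallel edges of label $1$ into one edge and splits them again. By~\eqref{Eq:Root}, $P_j=\widehat W$ for the thin web $W$ made of a sink and a source joined by $k-j$ edges. Put $U=P_2$, and let $U_i$ be the operator that attaches $U$ to the legs $i$ and $i+1$ modulo $N$. Then $U_i^2=U_i$ and $\rho U_i\rho^{-1}=U_{i+1}$. The operators $[2]U_i$ satisfy the relations of the Hecke algebra, and $P_j$ is the antisymmetrizer of the Hecke algebra on $j$ strands.

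The space $\cW_N$ is the Hecke module of rectangular shape, which is described by lattice paths in~\cite{DZ}. The \emph{Hamiltonian} of the model is
\[
H=\sum_{i=1}^N(1-U_i).
\]
For $k=2$, the space $\cW_N$ has the link patterns as a basis, and $H$ is the Hamiltonian of the $O(1)$ loop model. The next lemma provides the analogue of summing all components.

\begin{Lemma}\label{Lem:Chi}
Let $\chi:\cW_N\to\mathbb{C}$ be the linear form that joins the legs, in $n$ consecutive groups of $k$, to $n$ new sources and divides by $([k]!)^{n/2}$. Then $\chi(\widehat W)=1$ for every thin web $W$. In particular, $\chi U_i=\chi$ for all $i$.
\end{Lemma}

\begin{proof}
We must show that $\widehat W=1$ if $W$ is thin and has no legs.

First, inserting $U$ on two parallel edges of a web without legs does not change its invariant. Indeed, the rest of the web, seen on the sphere, is an endomorphism of the tensor square of the vector representation. It is therefore a linear combination of $1$ and $U$. Now $U^2=U$, and the closures of $1$ and $U$ have the values $[k]^2=1$ and $[k][k-1]/[2]=1$.

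Next, $P_{k-1}$ is a polynomial in $U_1,\dots,U_{k-2}$. Its coefficients add up to $1$, because $P_{k-1}U_i=P_{k-1}=P_{k-1}^2\neq0$. Hence a copy of $P_{k-1}$ may be replaced by $k-1$ parallel edges. Any edge of $W$ forms such a copy together with its two endpoints. So all vertices can be removed, and each remaining circle has the value $[k]=1$.
\end{proof}

\subsection{Fully packed webs}
Consider the grid with rows $1,\dots,m$, counted from the bottom, and columns $1,\dots,n$, together with $2m+2n$ external edges. The vertex $(r,c)$ is a sink if $r+c$ is even and a source otherwise. This directs all the edges.

\begin{Def}
A \emph{fully packed web} (FPW) is a labelling $f$ of the edges of this grid such that:
\begin{enumerate}
\item[(i)] Horizontal edges have labels in $\{0,1\}$, and vertical edges in $\{0,\dots,k-1\}$.
\item[(ii)] The four labels at each vertex add up to $k$.
\item[(iii)] A horizontal external edge has label $1$ at a sink and $0$ at a source.
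\item[(iv)] A vertical external edge has label $0$ at a sink and $k-1$ at a source.
\end{enumerate}
Its \emph{weight} is
\[
\wt(f)=([k]!)^{-n^2}\prod_{e\ \mathrm{vertical}}[f(e)+1].
\]
\end{Def}

For $k=2$ these are the FPLs of size $n$, each with weight $1$.

An FPW $f$ gives a thin web $W(f)$. Replace each edge $e$ by $f(e)$ parallel edges, and let each vertical external edge of label $k-1$ end in a new sink that has one leg. The base point is the top left corner.

There are $m+n=N$ legs. Indeed, if $m$ is even, then $m$ of them are horizontal and $n$ are vertical. If $m$ is odd, then so is $n$, and these numbers are $m+1$ and $n-1$. We can thus define
\begin{equation}\label{Eq:Psi}
\Psi=\sum_f\wt(f)\,\widehat{W(f)}\ \in\ \cW_N .
\end{equation}

FPWs also have a description by matrices, which are relatives of the higher spin ASMs of~\cite{BK}.

\begin{Prop}\label{Prop:Matrices}
FPWs are in bijection with the integer $m\times n$ matrices such that
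\begin{enumerate}
\item[(i)] the partial sums of each row lie in $\{0,1\}$ and end with $1$, and
\item[(ii)] the partial sums of each column lie in $\{0,\dots,k-1\}$ and end with $k-1$.
\end{enumerate}
The weight of a matrix is $([k]!)^{-n^2}\prod[s+1]$, where $s$ runs over its $mn$ partial column sums.
\end{Prop}

\begin{proof}
Write $f(e)$ on the edges directed upwards or to the left, $k-1-f(e)$ on those directed downwards, and $1-f(e)$ on those directed to the right. The condition at a vertex says that these numbers increase by the same amount along the row and along the column. This amount is the matrix entry. The conditions on the external edges give the initial and final sums. Finally, $[f(e)+1]=[k-f(e)]$ by~\eqref{Eq:Root}.
\end{proof}

%%%%%%%%%%%%%%%%
\section{Wieland gyration for fully packed webs}
\label{Sec:Gyr}
%%%%%%%%%%%%%%%%

Gyration of FPLs involves the unoccupied edges as well as the occupied ones. Accordingly we work with two colours, black and white.

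\begin{Def}[Ladders]
A \emph{ladder} consists of $n$ columns directed upwards and of horizontal \emph{rungs} at distinct heights. The rungs lie in the \emph{gaps} $0,\dots,n$, where gap $i$ is to the right of column $i$ and to the left of column $i+1$. At each height, column $c$ has a black label $b_c$ and a white label $w_c$. Its \emph{load} is $a_c=b_c+w_c$. A rung has a colour and a direction, and it moves one unit of its colour in its direction.

The \emph{value} of a ladder is the invariant of the web formed by the black labels and the black rungs, multiplied by $\sqrt{[j]}$ for each place where a white label changes between $j-1$ and $j$. The value is $0$ if some label is not in $\{0,\dots,k\}$.
\end{Def}

We write $F_i$ and $E_i$ for the black rungs in gap $i$ directed to the right and to the left, and $F_i'$ and $E_i'$ for the white ones. In a product, the rightmost factor is the lowest rung. All identities between ladders refer to their values.

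\begin{Lemma}\label{Lem:Rel}
Two rungs commute if they have different colours, if their gaps differ by at least $2$, or if they have opposite directions and lie in different gaps. For $0<i<n$ and $j=i\pm1$,
\begin{align}
E_iF_i-F_iE_i&=[b_i-b_{i+1}],\label{Eq:Comm}\\
F_i^2F_j+F_jF_i^2&=[2]F_iF_jF_i.\label{Eq:Serre}
\end{align}
Relation~\eqref{Eq:Serre} also holds for the $E_i$. The white rungs satisfy the same relations, with $w$ in place of $b$.
\end{Lemma}

\begin{proof}
For black rungs this is quantum skew Howe duality~\cite{CKM}. In our conventions, $F_i$ and $E_i$ move an element $a$ with weight $q^{(h_{<a}-h_{>a})/2}$. Here $h_{<a}$ and $h_{>a}$ are the contributions to $b_i-b_{i+1}$ of the elements smaller and larger than $a$. This is the action of the Chevalley generators on a $k$-fold tensor product.

For white rungs, the commutations are clear. Lowering and then raising a label $w$ gives the factor $[w]$, and the opposite order gives $[w+1]$. This remains true for $w=0$ and $w=k$, since $[0]=[k+1]=0$. The two relations now reduce to
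\[
[w][w'+1]-[w+1][w']=[w-w']\quad\text{and}\quad [w]+[w+2]=[2][w+1].\qedhere
\]
\end{proof}

For $0<i<n$ put $\bF_i=F_i+F_i'$ and $\bE_i=E_i+E_i'$. At the sides of the ladder, entering rungs will be black and leaving rungs white, so we put
\[
\bF_0=F_0,\qquad \bF_n=F_n',\qquad \bE_n=E_n,\qquad \bE_0=E_0'.
\]

\begin{Lemma}[Gyration]\label{Lem:Gyr}
If $i\in\{0,n\}$, or if $a_i=a_{i+1}$, then $\bE_i\bF_i=\bF_i\bE_i$.
\end{Lemma}

\begin{proof}
In the first case the colours differ. In the second, the commutator is $[b_i-b_{i+1}]+[w_i-w_{i+1}]=0$.
\end{proof}

For $k=2$ and loads equal to $2$, both sides are sums over the fillings of one cell, and Wieland's local operation matches their terms.

For $p,\ell\geq0$ define the \emph{layers}
\[
\cF_p=\prod_{i\equiv p}\bF_i,\qquad \cE_\ell=\prod_{i\not\equiv\ell}\bE_i,
\]
where $0\leq i\leq n$, and $\equiv$ denotes congruence modulo $2$. A \emph{shuffle of type $(p,\ell)$} is a product of $\cF_0,\dots,\cF_{p-1}$ and $\cE_0,\dots,\cE_{\ell-1}$ in which each of the two families appears in this order from the bottom up. At the bottom, the odd columns have load $k-1$ and the even columns have load $k+1$. By induction, the loads at the top are
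\begin{equation}\label{Eq:Loads}
a_c=\begin{cases}k&\text{if }p\not\equiv\ell,\\ k-1&\text{if }p\equiv\ell\not\equiv c,\\ k+1&\text{if }p\equiv\ell\equiv c.\end{cases}
\end{equation}
When $p\equiv\ell$, we impose the following \emph{boundary labels} $(b_c,w_c)$:
\begin{equation}\label{Eq:Boundary}
\begin{array}{c|cc}
&\text{load }k-1&\text{load }k+1\\ \hline
\text{top}&(k-1,0)&(k,1)\\
\text{bottom}&(0,k-1)&(1,k)
\end{array}
\end{equation}
Once the black labels $0$ and $k$ are erased and the top edges of label $k-1$ are reversed, all legs are incoming and have label $1$.

\begin{Thm}\label{Thm:Gyr}
There is a constant $C>0$ such that every shuffle of type $(m,m)$ with the boundary labels~\eqref{Eq:Boundary} has the value $C\Psi$.
\end{Thm}

\begin{proof}
The layers $\cF_p$ and $\cE_\ell$ commute when they stand on a shuffle of type $(p,\ell)$. Indeed, if $p\equiv\ell$ they occupy different gaps. Otherwise all loads are equal, and Lemma~\ref{Lem:Gyr} applies. Hence all shuffles of the same type have the same value.

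Take the shuffle made of the $m$ rows $\cF_{r-1}\cE_{r-1}$, for $1\leq r\leq m$. In row $r$, the two rungs at column $c$ both arrive if $(r,c)$ is a sink, and both depart if it is a source. We contract their endpoints to one vertex of the grid.

Given the colours of the rungs, set $f=1$ on the black rungs and $f=0$ on the white ones. A vertical edge $e$ directed upwards in the grid has load $k-1$, and we write its labels as $(f(e),k-1-f(e))$. One directed downwards has load $k+1$, and we write its labels as $(k-f(e),f(e)+1)$. In this way the ladders with all labels in $\{0,\dots,k\}$ correspond bijectively to FPWs. The black web has the invariant $\langle W(f)\rangle/\prod_e[f(e)]!$, where $e$ runs over the vertical edges.

At a vertex, let $e$ and $e'$ be the vertical edges directed upwards and downwards. The white label moves monotonically between $k-1-f(e)$ and $f(e')+1$. By~\eqref{Eq:Root} this contributes
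\[
\left(\frac{[f(e')+1]!}{[k-1-f(e)]!}\right)^{1/2}=\left(\frac{[f(e)+1]!\,[f(e')+1]!}{[k]!}\right)^{1/2}.
\]
The external labels are fixed, so the product of these factors is a positive constant times $\prod_e[f(e)+1]!$. The ladder of $f$ therefore has the value $\prod_e[f(e)+1]\,\langle W(f)\rangle$, up to a positive constant. As $|W(f)|$ does not depend on $f$, the result follows.
\end{proof}

We can now state the correspondence and the enumeration formula.

\begin{Thm}\label{Thm:RS}
The vector $\Psi$ in~\eqref{Eq:Psi} satisfies
\[
\rho\Psi=\Psi\qquad\text{and}\qquad H\Psi=0.
\]
It is the ground state of $H$ on $\cW_N$: it is nonzero, the eigenvalue $0$ is simple, and all other eigenvalues have positive real part.
\end{Thm}

\begin{Thm}\label{Thm:Sum}
The total weight of all FPWs is
\[
\chi(\Psi)=\sum_f\wt(f)=A_n^{(k)}.
\]
\end{Thm}

%%%%%%%%%%%%%%%%
\section{The drifting line}
\label{Sec:Drift}
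%%%%%%%%%%%%%%%%

By Theorem~\ref{Thm:Gyr}, two layers $\cF_p$ and $\cF_{p+1}$ may be brought next to each other. Together they have one rung in each gap, so they form a line across the ladder. We deform it as follows.

\begin{Def}
For $u=(u_1,\dots,u_n)$, the \emph{line} $L(u)$ is the sum over all ways of putting one rung directed to the right in each gap, black in gap $0$ and white in gap $n$. Let $x$ be the rung that arrives at column $c$, and $y$ the one that departs from it. If their colours differ, their order does not matter, and they are taken with coefficient $1$. If their colours agree, we take the combination
\[
[u_c]\,yx+[1-u_c]\,xy
\]
of the two orders. The line $\overline L(u)$ is defined in the same way with rungs directed to the left, black in gap $n$ and white in gap $0$.
\end{Def}

This is well defined because rungs in distant gaps commute. A line preserves the loads and has exactly one leg on the sides of the ladder. If both of its rungs at column $c$ are white, then by~\eqref{Eq:Trig} this column only contributes the scalar
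\begin{equation}\label{Eq:White}
[u_c][w_c+1]+[1-u_c][w_c]=[w_c+u_c].
\end{equation}

For $t$ near $0$, put
\begin{equation}\label{Eq:R}
R(t)=\frac{[1-t]+[2][t]\,U}{[1+t]}=U+\frac{[1-t]}{[1+t]}\,(1-U),
\end{equation}
and let $R_i(t)$ attach $R(t)$ to the legs $i$ and $i+1$. We have $R(t)R(-t)=1$. Both $U$ and $R(t)$ act trivially on two legs that end in the same sink.

\subsection{Moving the line through a layer}

\begin{Lemma}\label{Lem:Inner}
Let $0<i<n$.
\begin{enumerate}
\item[(i)] If $u_{i+1}-u_i=a_i-a_{i+1}+1$, where the loads are read below both factors, then $\bE_iL(u)=L(u)\bE_i$.
\item[(ii)] If $u_{i+1}=u_i+1$, then $\bF_iL(u)=L(\tilde u)\bF_i$, where $\tilde u$ arises from $u$ by exchanging $u_i$ and $u_{i+1}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Fix the colours of the line in all gaps other than $i$, and the orders at all columns other than $i$ and $i+1$. Let $x$ and $z$ be its rungs in the gaps $i-1$ and $i+1$; they commute. The rungs further away commute with those in gap $i$ and can be ignored. Write $y=F_i$ and $y'=F_i'$, and abbreviate $(u_i,u_{i+1})$ to $(u,v)$. We will only use Lemma~\ref{Lem:Rel}, which is symmetric in the colours, so we may assume that $x$ is black.

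If $z$ is white, the relevant part of the line is $M(u,v)=zX_u+Z_vx$, where
\[
X_u=[u]yx+[1-u]xy,\qquad Z_v=[v]zy'+[1-v]y'z .
\]
If $z$ is black, it is $M(u,v)=Y(u,v)+xzy'$, where
\[
Y(u,v)=[u][v]\,zyx+[1-u][v]\,xzy+[u][1-v]\,yxz+[1-u][1-v]\,xyz .
\]

(i) Let $h=b_i-b_{i+1}$ and $h'=w_i-w_{i+1}$, so that $h+h'+1=v-u$. Each of $x$ and $z$ commutes with $\bE_i$ and raises $h$ or $h'$ by one, according to its colour. By~\eqref{Eq:Comm} and~\eqref{Eq:Trig}, the commutator $\bE_iM-M\bE_i$ is $xz$ times a scalar. If $z$ is white, this scalar is
\[
[h+u]+[h'+1-v]=0 .
\]
If $z$ is black, it is
\[
[v][h+u]+[1-v][h+u+1]+[h']=[h+u+1-v]+[h']=0 .
\]

(ii) We show that $(y+y')M(u,u+1)-M(u+1,u)(y+y')$ vanishes in each degree in $y'$. Put $\alpha=[u]$, $\beta=[1+u]$ and $\gamma=[1-u]$. Then $\beta-\gamma=[2]\alpha$ and $\beta\gamma+\alpha^2=1$.

Let $z$ be white. The terms of degree $0$ and $2$ vanish by~\eqref{Eq:Serre}, because
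\begin{align*}
yX_u-X_{u+1}y&=\alpha\,(y^2x-[2]yxy+xy^2),\\
y'Z_{u+1}-Z_uy'&=-\alpha\,(y'^2z-[2]y'zy'+zy'^2).
\end{align*}
The term of degree $1$ is
\[
y'z(\alpha yx+\gamma xy)+(\beta zy'-\alpha y'z)yx-zy'(\beta yx-\alpha xy)-(\alpha zy'+\gamma y'z)xy=0 .
\]

Let $z$ be black. The term of degree $2$ is clearly zero. We have
\begin{align*}
Y(u,u+1)&=\alpha\beta\,zyx-\alpha\gamma\,xyz+\beta\gamma\,xzy-\alpha^2\,yxz,\\
Y(u+1,u)&=\alpha\beta\,zyx-\alpha\gamma\,xyz-\alpha^2\,xzy+\beta\gamma\,yxz .
\end{align*}
Their difference is $xzy-yxz$, so the term of degree $1$ vanishes. With $D=y^2xz-xzy^2$, the term of degree $0$ is
\[
\alpha\beta\,(yzyx-zyxy)-\alpha\gamma\,(yxyz-xyzy)-\alpha^2D .
\]
By~\eqref{Eq:Serre}, both expressions in parentheses equal $D/[2]$. So this term vanishes as well.
\end{proof}

The next lemma deals with the two outer gaps. We denote the unit vectors by $\epsilon_c$.

\begin{Lemma}\label{Lem:Outer}
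The rungs $\bE_0$ and $\bE_n$ commute with $L(u)$. Moreover,
\[
L(u+\epsilon_n)\,\bF_n=\bF_nL(u),\qquad L(u)\,\bF_0=R(u_1)\big(\bF_0L(u+\epsilon_1)\big),
\]
where $R(u_1)$ is attached to the two legs on the left side.
\end{Lemma}

\begin{proof}
The first claim follows from the commutations in Lemma~\ref{Lem:Rel}. The identity for $\bF_n$ is clear when the line is black in gap $n-1$. When it is white there, it follows from~\eqref{Eq:White}, since $\bF_n$ lowers $w_n$ by one.

For the last identity, let $t=u_1$ and let $z$ be the rung of the line in gap $1$. If $z$ is white, the two legs can be contracted into one sink, and there is nothing to prove. Let $z$ be black. After $U$ is attached, the two rungs $F_0$ start from an auxiliary column of label $2$. So~\eqref{Eq:Serre} applies and gives
\[
[2]\,U(F_0zF_0)=U(F_0^2z+zF_0^2)=F_0^2z+zF_0^2 .
\]
By~\eqref{Eq:R}, it follows that
\[
R(t)\big([1+t]F_0zF_0-[t]F_0^2z\big)=[t]\,zF_0^2+[1-t]\,F_0zF_0 ,
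\]
which is the claim.
\end{proof}

Let $L_p(t)$ and $\overline L_p(t)$ be the lines with $u_c=t$ for $c\equiv p$ and $u_c=t+1$ for $c\not\equiv p$. By definition,
\begin{equation}\label{Eq:Zero}
L_p(0)=\cF_{p+1}\cF_p .
\end{equation}

\begin{Prop}\label{Prop:Drift}
On top of a shuffle of type $(p,\ell)$, we have
\begin{align*}
L_p(t)\,\cE_\ell&=\cE_\ell\,L_p(t),& L_{p+1}(t)\,\cF_p&=R(t)\big(\cF_p\,L_p(t)\big),\\
\overline L_\ell(t)\,\cF_p&=\cF_p\,\overline L_\ell(t),& \overline L_{\ell+1}(t)\,\cE_\ell&=R(t)\big(\cE_\ell\,\overline L_\ell(t)\big).
\end{align*}
Here $R(t)$ is attached to the legs of the line and of the layer if the layer has a leg, and it is omitted otherwise.
\end{Prop}

\begin{proof}
Let $i$ be an inner gap of $\cE_\ell$. By~\eqref{Eq:Loads}, the pair $(u_{i+1}-u_i,\,a_i-a_{i+1})$ equals $(1,0)$ if $i\equiv p$, and $(-1,-2)$ otherwise. So Lemma~\ref{Lem:Inner}(i) applies. At an inner gap $i$ of $\cF_p$ we have $(u_i,u_{i+1})=(t,t+1)$, so Lemma~\ref{Lem:Inner}(ii) applies. Together with Lemma~\ref{Lem:Outer} this proves the first two identities. The other two are their mirror images, and the relations we have used are invariant under reflection.
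\end{proof}

\subsection{Turning the line at the boundary}

At the top and at the bottom of a shuffle with $p\equiv\ell$, both lines have $u_c=t+1$ where the load is $k-1$, and $u_c=t$ where it is $k+1$. There we simply write $L(t)$ and $\overline L(t)$.

\begin{Prop}\label{Prop:Turn}
Suppose that the line stands directly on the bottom boundary~\eqref{Eq:Boundary}, and that this boundary has $d$ legs. Number them, together with the leg of the line, counterclockwise from $1$ to $d+1$. Then
\[
L(t)=R_1(t)\cdots R_d(t)\,\overline L(-t).
\]
At the top boundary, with the analogous notation,
\[
\overline L(-t)=R_1(t)\cdots R_d(t)\,L(t).
\]
\end{Prop}

\begin{proof}
At the bottom, each column has $b_c=0$ or $w_c=k$. So a line cannot arrive white and depart black. Hence it is black up to some column $c$ and white afterwards.

Consider $L(t)$. Where it is black, it contributes $[1+t]$ at a column with labels $(0,k-1)$. At a column with labels $(1,k)$ it contributes $[t][2]U+[1-t]=[1+t]R(t)$. Where it is white, it contributes $[k+t]=[1-t]$ at columns of both kinds, by~\eqref{Eq:White} and~\eqref{Eq:Root}. The same holds for $\overline L(-t)$, with $-t$ in place of $t$.

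Let $j$ and $j'$ be the numbers of legs in the columns $1,\dots,c-1$ and $1,\dots,c$. The terms of $L(t)$ and of $\overline L(-t)$ that change colour at column $c$ are then
\begin{gather*}
[1+t]^{c-1}[1-t]^{n-c}\,R_1(t)\cdots R_j(t)\,J_c,\\
[1+t]^{c-1}[1-t]^{n-c}\,R_d(-t)\cdots R_{j'+1}(-t)\,J_c .
\end{gather*}
The factor $J_c$ is the same in both. It raises $b_c$ and lowers $w_c$ by one, and it leads the $d+1$ legs to the columns without crossings. If $j'=j+1$, then $J_c$ merges the legs $j+1$ and $j+2$, so that $R_{j+1}(t)J_c=J_c$. Since $R(t)R(-t)=1$, the first identity holds term by term.

For the second identity, turn the ladder by $180$ degrees and reverse its columns, replacing $(b,w)$ by $(k-b,k-w)$. The black web is merely rotated, and the white factors are unchanged by~\eqref{Eq:Root}. Top labels of load $k\pm1$ become bottom labels of load $k\mp1$. The order of the rungs is reversed, which replaces $u_c$ by $1-u_c$. Thus $L(t)$ and $\overline L(-t)$ are exchanged. The computation above did not depend on the arrangement of the two kinds of columns, so it applies.
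\end{proof}

\subsection{The ground state}

Fix a shuffle of type $(m-2,m)$. Put $L(t)$ on top of it, impose the boundary labels~\eqref{Eq:Boundary}, and denote the value by $\Phi(t)\in\cW_N$. By~\eqref{Eq:Zero} and Theorem~\ref{Thm:Gyr}, we have $\Phi(0)=C\Psi$.

\begin{Prop}\label{Prop:Scatter}
We have $\Phi(t)=R_1(t)R_2(t)\cdots R_{N-1}(t)\,\rho^{-1}\Phi(t)$.
\end{Prop}

\begin{proof}
The leg of the line has the number $1$ in $\Phi(t)$, and hence the number $N$ in $\rho^{-1}\Phi(t)$. Starting from the latter vector, we use Propositions~\ref{Prop:Drift} and~\ref{Prop:Turn} to
\begin{enumerate}
\item turn $L(t)$ into $\overline L(-t)$ at the top,
\item move $\overline L(-t)$ down through all the layers,
\item turn it into $L(t)$ at the bottom, and
\item move $L(t)$ up through all the layers.
\end{enumerate}
The leg of the line travels clockwise along the four sides and passes every other leg exactly once. Whenever its number drops from $i+1$ to $i$, the vector is multiplied by $R_i(t)$. In the second step this is because $R_i(-t)^{-1}=R_i(t)$. All other moves leave the vector unchanged, and we end with $\Phi(t)$.
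\end{proof}

To identify the ground state, we need the Perron--Frobenius property of $H$. It rests on known facts about canonical bases.

\begin{Lemma}\label{Lem:PF}
The eigenvalue $0$ of $H$ on $\cW_N$ is simple, and all other eigenvalues have positive real part.
\end{Lemma}

\begin{proof}
The $U_q(\mathfrak{sl}_k)$-invariant tensors have a basis of webs that is unitriangular with respect to the tensor basis~\cite{Westbury}. So $\cW_N$ is the specialization of their integral form, and it has a dual canonical basis. Up to signs, this is the Kazhdan--Lusztig basis of the cell module of rectangular shape~\cite{FKK}. In the Kazhdan--Lusztig basis, the entries of $[2]U_1,\dots,[2]U_{N-1}$ are $[2]$ or nonnegative integers~\cite{KL}. For generic $q$ the module stays irreducible on $N-1$ strands, so the matrix $U_1+\dots+U_{N-2}$ is irreducible.

In this basis, $\rho$ is a scalar multiple of a signed permutation matrix~\cite[Proposition~28.2.4]{Lusztig}; see also~\cite{Rhoades}. It conjugates $U_1+\dots+U_{N-2}$ to a nonnegative matrix, so all the signs agree. Hence $U_N$ is nonnegative too, and $U_1+\dots+U_N$ is nonnegative and irreducible.

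Since $[1],\dots,[k]$ are positive, the Hecke algebra on $k$ strands is semisimple, and Young's orthogonal form represents $U_1,\dots,U_{k-1}$ by orthogonal projections~\cite{Wenzl}. The powers of their average therefore converge to $P_k$. So attaching $P_k$ to each of the $n$ consecutive groups of $k$ legs is an operator with a nonnegative matrix. This operator is $\phi\mapsto\chi(\phi)\widehat\Omega$, where $\Omega$ consists of $n$ sinks. It follows that a nonzero multiple of $\chi$ is a nonnegative row vector.

By Lemma~\ref{Lem:Chi}, this vector is a left eigenvector of $U_1+\dots+U_N$ with eigenvalue $N$. By the Perron--Frobenius theorem, $N$ is the spectral radius and is a simple eigenvalue.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:RS}]
As $R(0)=1$, Proposition~\ref{Prop:Scatter} at $t=0$ gives $\rho\Psi=\Psi$. By~\eqref{Eq:R} we have $R'(0)=-\kappa(1-U)$, where $\kappa=2\theta\cot\theta\neq0$. Differentiating the same proposition at $t=0$ yields
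\[
(1-\rho^{-1})\,\Phi'(0)=-\kappa C\sum_{i=1}^{N-1}(1-U_i)\Psi .
\]
Apply $1+\rho+\dots+\rho^{N-1}$. The left side becomes $0$. Since $\rho^j(1-U_i)\Psi=(1-U_{i+j})\Psi$, the right side becomes $-\kappa C(N-1)H\Psi$. Thus $H\Psi=0$.

By Lemma~\ref{Lem:Chi}, $\chi(\Psi)=\sum_f\wt(f)$. The weights are positive, and a stack of $k-1$ identity matrices gives an FPW by Proposition~\ref{Prop:Matrices}. So $\Psi\neq0$, and Lemma~\ref{Lem:PF} completes the proof.
\end{proof}

%%%%%%%%%%%%%%%%
\section{Applications and enumeration}
\label{Sec:App}
%%%%%%%%%%%%%%%%

\subsection{A Markov chain on trivalent webs}

For $k=3$, the thin webs without circles, digons and squares are called \emph{non-elliptic}, and they form a basis of $\cW_N$~\cite{Kup2}. Here $[2]=\sqrt2$ and $[3]=1$. For the normalized invariants $\widehat W$, Kuperberg's relations then read as follows: a circle is deleted, a digon is replaced by an edge, and a square is the average of its two resolutions. So a web can be \emph{reduced} at random, by tossing a fair coin at each square. Theorems~\ref{Thm:RS} and~\ref{Thm:Sum} take the following form.

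\begin{Prop}
Consider the Markov chain on non-elliptic webs with $3n$ incoming legs that attaches $U$ to a uniformly chosen pair of neighbouring legs and reduces the result. Its unique stationary distribution is the law of the reduction of $W(f)$, where an FPW $f$ with $\nu$ vertical edges of label $1$ has probability $2^{(\nu-n^2)/2}/A_n^{(3)}$.
\end{Prop}

For $n=2$ there are five non-elliptic webs. The webs $T_1,T_2,T_3$ consist of two sinks, one of which receives the legs $i,i+1,i+2$ in the case of $T_i$. The webs $S_1,S_2$ have three sinks around a source, and in $S_i$ the legs $i$ and $i+1$ share a sink. The six FPWs are determined by the labels of their inner horizontal edges, read from the bottom up. With all webs normalized, we find:
\[
\begin{array}{c|cccccc}
f&0000&1111&1001&0110&0011&1100\\ \hline
\wt(f)&1&1&1/2&1/2&1&1\\
W(f)&T_3&(T_1+T_2)/2&T_1&T_2&S_1&S_2
\end{array}
\]
Thus the stationary distribution is uniform, and the total weight is $A_2^{(3)}=5$.

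\subsection{The numbers $A_n^{(k)}$}

Let $\lambda$ be the partition in which each of $n-1,\dots,1,0$ occurs $k$ times. By Weyl's dimension formula, see~\cite{DZ}, the Schur polynomial $s_\lambda$ in $N$ variables satisfies
\begin{equation}\label{Eq:Schur}
s_\lambda(1,\dots,1)=(k+1)^{\binom n2}A_n^{(k)} .
\end{equation}

As in Kuperberg's proof of the ASM theorem~\cite{Kup1}, we start from Izergin's determinant. We fuse its columns as in~\cite{CFK}, and then turn it into a Schur polynomial. For $k=2$ the last step is due to Stroganov and Okada~\cite{Stroganov,Okada}; related results for square matrices of higher spin are in~\cite{FB}.

Give the entry $(r,j)$ of an $m\times m$ ASM the weight $1$ if it is nonzero. A zero entry has the weight $[x_r-z_j]$ if the partial sums of its row and of its column agree there, and the weight $[x_r-z_j+1]$ otherwise. Write $V(\xi)=\prod_{i<j}[\xi_i-\xi_j]$. Izergin's formula~\cite{Izergin,Kup1} states that the total weight of all ASMs is
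\begin{equation}\label{Eq:IK}
(-1)^{\binom m2}\frac{\prod_{r,j}[x_r-z_j][x_r-z_j+1]}{V(x)V(z)}\,\det\left(\frac1{[x_r-z_j][x_r-z_j+1]}\right).
\end{equation}

Now let
\[
B_d(u,s)=\begin{pmatrix}[u+s]&[d-s]\\ [s]&[u+d-s]\end{pmatrix},
\]
with rows and columns indexed by $0$ and $1$. Consider the entry $(r,c)$ of a matrix as in Proposition~\ref{Prop:Matrices}. Let $s$ be the partial column sum before it, and let $\sigma,\sigma'$ be the partial row sums before and after it. We give it the weight $B_{k-1}(x_r-y_c+1,s)_{\sigma\sigma'}$, and we denote by $Z(x,y)$ the total weight of all these matrices. When all $x_r$ and $y_c$ are zero, the weight of the entry is $[s'+1]$ by~\eqref{Eq:Root}, where $s'$ is the partial column sum after it. Hence
\begin{equation}\label{Eq:Z0}
Z(0,0)=([k]!)^{n^2}\sum_f\wt(f).
\end{equation}

\begin{Lemma}\label{Lem:Fusion}
For $z=(y_1-1,\dots,y_1-k+1,\ \dots,\ y_n-1,\dots,y_n-k+1)$, the expression~\eqref{Eq:IK} equals
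\[
Z(x,y)\prod_{r,c}\prod_{j=2}^{k-1}[x_r-y_c+j].
\]
\end{Lemma}

\begin{proof}
The weights of an ASM entry form the matrix $B_1(x_r-z_j,\varepsilon)$, where $\varepsilon\in\{0,1\}$ is the partial column sum before it. From $[a][b+1]-[a+1][b]=[a-b]$ we get
\[
B_d(u,s)\,B_1(u+d,\varepsilon)=[u+d]\,B_{d+1}(u,s+\varepsilon).
\]
Split the columns into $n$ groups of $k-1$, and put $u=x_r-y_c+1$. Summing over the entries of row $r$ in group $c$ gives the matrix $[u+1]\cdots[u+k-2]\,B_{k-1}(u,s)$. It depends on the preceding partial column sums in the group only through their total $s$. We may therefore carry out these summations row by row, starting with the last row, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Sum}]
Let the $x_r$ and $y_c$ be generic real numbers, and let $\doteq$ denote equality of absolute values. Put $\delta=2\sin\theta$, $y_{cc'}=y_c-y_{c'}$ and
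\[
\varphi(\xi)=\prod_{j=0}^k[\xi+j]=\frac{2\sin\pi\xi}{\delta^{k+1}},\qquad \Pi=\prod_{c<c'}\varphi(y_{cc'}).
\]
For $1\leq c\leq n$ and $0\leq j\leq k-1$, let
\[
g_{c,j}(\xi)=\frac{\prod_{c'=1}^n\varphi(\xi-y_{c'})}{[\xi-y_c+j][\xi-y_c+j+1]} .
\]
With $z$ as in Lemma~\ref{Lem:Fusion}, we obtain
\begin{equation}\label{Eq:Zdet}
Z(x,y)\doteq\frac{\det\big(g_{c,j}(x_r)\big)_{j\geq1}}{V(x)V(z)\prod_{r,c}[x_r-y_c]} .
\end{equation}

Each $g_{c,j}$ is a product of $(k+1)n-2$ brackets. It is thus a linear combination of the functions $q^{(2l-(k+1)n)\xi}$ with $0<l<(k+1)n$. Moreover,
\[
\sum_{i=0}^k(-1)^{ni}g_{c,j}(\xi+i)=0,
\]
because $1/([v][v+1])=\sin\theta\,(\cot\theta v-\cot\theta(v+1))$ telescopes over a full period. Hence only the $N$ values of $l$ that are not divisible by $k+1$ occur. As a function of $\xi=(\xi_1,\dots,\xi_N)$, the $N\times N$ determinant $D(\xi)=\det(g_{c,j}(\xi_i))$ is therefore proportional, in absolute value, to
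\[
\Delta(\xi)=\det\big(q^{2l\xi_i}\big)\doteq\delta^{\binom N2}\,V(\xi)\,s_\lambda(q^{2\xi_1},\dots,q^{2\xi_N}).
\]

We compare its values at $(x,y)$ and at the point $\eta$ with coordinates $y_c-j$, for $0\leq j\leq k-1$. The function $g_{c,j}$ vanishes at all these coordinates except $y_c-j$ and $y_c-j-1$, and
\[
g_{c,j}(y_c-j)\doteq[k]!\prod_{c'\neq c}\varphi(y_{cc'}).
\]
So the matrix of $D(\eta)$ is triangular and that of $D(x,y)$ is block triangular. With $G=([k]!)^n\Pi^2$, we get $D(\eta)\doteq G^k$ and $D(x,y)\doteq G\det(g_{c,j}(x_r))_{j\geq1}$. Thus~\eqref{Eq:Zdet} becomes
\begin{equation}\label{Eq:ZSchur}
Z(x,y)\doteq\frac{G^{k-1}\,\delta^{\binom N2}\,V(y)}{\Delta(\eta)\,V(z)}\;s_\lambda(q^{2x},q^{2y}).
\end{equation}

It remains to compute the denominator. Let $v_d=[1]!\,[2]!\cdots[d-1]!$. Write $l=(k+1)a+b$ with $0\leq a<n$ and $1\leq b\leq k$. The entries of $\Delta(\eta)$ are $q^{-2bj}\,q^{2by_c}\,e^{2\pi\mathrm{i}ay_c}$. Hence it factors into Vandermonde determinants:
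\[
\Delta(\eta)\doteq\det\big(q^{-2bj}\big)^n\det\big(e^{2\pi\mathrm{i}ay_c}\big)^k\doteq\delta^{\binom N2+k\binom n2}\,v_k^n\,\Pi^k .
\]
Among the differences $i-j$ with $1\leq i,j\leq k-1$, the residue $0$ modulo $k+1$ occurs $k-1$ times, each of $\pm1$ occurs $k-2$ times, and any other residue occurs $k-3$ times. Therefore
\[
V(z)\doteq v_{k-1}^n\,\Pi^{k-3}\,V(y)^2\prod_{c<c'}[y_{cc'}+1][y_{cc'}-1].
\]
Finally, $v_kv_{k-1}=([k]!)^{k-2}$ by~\eqref{Eq:Root}. Substituting all this into~\eqref{Eq:ZSchur} gives
\[
Z(x,y)\doteq([k]!)^n\,s_\lambda(q^{2x},q^{2y})\prod_{c<c'}\frac{\varphi(y_{cc'})}{\delta^k\,[y_{cc'}][y_{cc'}+1][y_{cc'}-1]} .
\]

Let all variables tend to $0$. Since $\delta^k[k]!=\prod_{j=1}^k2\sin j\theta=k+1$, each factor of the product tends to $([k]!)^2/(k+1)$ in absolute value. As $Z(0,0)$ is positive,~\eqref{Eq:Schur} gives $Z(0,0)=([k]!)^{n^2}A_n^{(k)}$. The theorem now follows from~\eqref{Eq:Z0} and Lemma~\ref{Lem:Chi}.
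\end{proof}

\begin{Rem}
Theorem~\ref{Thm:Sum} presents $A_n^{(k)}$ as a domain wall partition function with positive weights, and Theorem~\ref{Thm:RS} distributes it over the components of the ground state. For $k\geq3$ the weights are not integers in general. We do not know a natural set of unweighted objects with $A_n^{(k)}$ elements.
\end{Rem}

\end{document}
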